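\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{condintro}[thmintro]{Condition}
\newtheorem{corintro}[thmintro]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Sc}{\mathrm{sc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\oU}{\overline U}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}

\begin{document}

\title{Types, compact induction and central isogenies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field of residual
characteristic $p$. It has long been expected that every irreducible supercuspidal
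$G$-representation is compactly induced, and that every Bernstein block of $G$ has a type in the
sense of Bushnell and Kutzko.

We prove both statements for all $G$ when $p \geq 11$, with no condition on the rank or the
ramification of $G$. For groups of classical type $p \geq 5$ suffices, and for groups of inner
type $A$ there is no condition on $p$.

We start from the known results for one group in each isogeny class, and transport them along
homomorphisms with commutative kernel and cokernel. Spin groups are reached by reduction modulo 2.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a non-archimedean local field, with residue field $k_F$ of characteristic $p$.
Let $\mc G$ be a connected reductive $F$-group and put $G = \mc G(F)$. The study of smooth complex
$G$-representations by restriction to compact open subgroups is guided by two conjectures:
\begin{equation}\label{eq:1}
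\begin{split}
&\text{every irreducible supercuspidal $G$-representation is compactly induced}\\
&\text{from an open subgroup which is compact modulo the centre,}
\end{split}
\end{equation}
\begin{equation}\label{eq:2}
\text{every inertial equivalence class $\mf s = [M,\pi]_G$ admits a type.}
\end{equation}
An $\mf s$-type \cite{BuKu3} is an irreducible representation $\tau$ of a compact open subgroup
of $G$, such that the irreducible $G$-representations containing $\tau$ are precisely those with
cuspidal support in $\mf s$. It identifies the Bernstein block of $\mf s$ with the module category
of the Hecke algebra $\mc H(G,\tau)$.

There are two main approaches. The first applies to groups that split over a tamely ramified
extension. Building on work of Yu \cite{Yu}, Kim and Kim--Yu \cite{KiYu}, Fintzen \cite{Fin1}
proved \eqref{eq:1} and \eqref{eq:2} for such groups when $p$ does not divide the order of the Weyl
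group. For fixed $p$, this bounds the ranks of the simple factors of $\mc G$.

The second approach allows arbitrary rank, but is tied to particular matrix groups. It has been
completed for $GL_n$ \cite{BuKu1,BuKu4}, its inner forms \cite{SeSt1,SeSt2} and $SL_n$
\cite{BuKu2,GoRo}. For $p \neq 2$ it has been completed for unitary, symplectic and special
orthogonal groups \cite{Ste2,MiSt} and their quaternionic forms \cite{Sko2,SkYe}. Ngo \cite{Ngo}
lifted Stevens' construction of cuspidal types to spin groups. For inner forms of $SL_n$, the
paper \cite{ABPS} provides idempotents for finite packets of Bernstein blocks, rather than types for
single blocks. Apart from these two approaches, \eqref{eq:1} is known in relative rank one
\cite{Wei}. As far as we know, there was no prime $p$ for which \eqref{eq:1} or \eqref{eq:2} was
known for all reductive groups.

Write the simply connected cover of the derived group of $\mc G$ as
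$\mc G_\Sc = \prod_i \mathrm{Res}_{F_i/F}\, \mc G_i$, with $\mc G_i$ absolutely almost simple.

\begin{condintro}\label{cond:1}
For every $i$ at least one of the following holds:
\begin{itemize}
\item[(i)] $\mc G_i$ is an inner form of $SL_n$;
\item[(ii)] $p \neq 2$, and $\mc G_i$ has type $A$, $B$, $C$ or $D$ and is not a triality form;
\item[(iii)] $p$ does not divide the order of the absolute Weyl group of $\mc G_i$.
\end{itemize}
\end{condintro}

\begin{thmintro}\label{thm:A}
Under Condition \ref{cond:1}, every irreducible supercuspidal $G$-representation is compactly
induced from the stabilizer of a point of the reduced Bruhat--Tits building.
\end{thmintro}

\begin{thmintro}\label{thm:B}
Assume Condition \ref{cond:1}, with the extra requirement $|k_{F_i}| > 3$ in \textup{(ii)}.
Then every inertial equivalence class for $G$ admits a type.
\end{thmintro}

The order of an exceptional Weyl group has no prime divisor larger than 7, so:

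\begin{corintro}\label{cor:C}
If $p \geq 11$, then \eqref{eq:1} and \eqref{eq:2} hold for every connected reductive $F$-group.
\end{corintro}

For instance, Theorem \ref{thm:B} applies to all inner forms of $SL_n$, for every $p$. When
$p \geq 5$ it applies to all special unitary, similitude, spin and general spin groups, to their
central quotients and to their inner forms.

Our starting point is Solleveld's treatment \cite{Sol} of homomorphisms with commutative kernel
and cokernel. He reduces the study of pullback along such a map to a few elementary cases. The
substantial ones are central quotients and conjugation by $G_\ad = \mc G_\ad(F)$, and he follows
the types for principal series and unipotent representations through those. In \cite{Sol} the
types are given, and the goal is functoriality of the local Langlands correspondence. We use the
same two operations to construct types: we look for data on $G_\Sc$ that behave well under
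$G_\ad$, and push these forward to $G$. For Yu's construction, restriction to the derived group
was studied in \cite{Bou}. In our generality there are three difficulties.

\begin{itemize}
\item \textbf{Restriction creates new intertwining.}\\
The pullback of an irreducible representation may be reducible, and even have multiplicities
\cite{AdPr}. We control this with the uniqueness of cuspidal types up to conjugacy.

\item \textbf{Covers are not canonical.}\\
Types for non-cuspidal blocks are usually built as covers \cite{BuKu3}. The new intertwining
elements have no obvious reason to normalize a given cover. We replace covers by Dat's parahoric
induction \cite{Dat,CMO}, which depends only on a point of the building and a parabolic subgroup.

\item \textbf{Spin groups have genuine representations.}\\
These do not come from the special orthogonal group. But they do so after reduction modulo 2,
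and that reduction loses no information about pro-$p$ subgroups. Hence we can appeal to the
2-modular theory of classical groups.
\end{itemize}

We do not claim that our types are covers. We do not treat the simple factors excluded by
Condition \ref{cond:1}, although Theorem \ref{thm:2.3} is a reduction to simple groups valid
for every $p$.

Sections \ref{sec:1} and \ref{sec:2} contain that reduction. Section \ref{sec:3} and Paragraph
\ref{par:4.1} state what we take from the existing constructions of types. Paragraph \ref{par:4.2}
checks a criterion of Dat for classical groups and their spin covers. The proofs of Theorems
\ref{thm:A} and \ref{thm:B} are completed in Section \ref{sec:5}.

\numberwithin{equation}{section}

\section{Intertwining by the adjoint group}\label{sec:1}

All representations are smooth, and they are complex unless stated otherwise. We write $\ind$ for
compact induction. For a compact group $C$, let $e_C$ be the projection onto the $C$-invariants.

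Let $q : \mc G_\Sc \to \mc G$ be the canonical map. For a Levi subgroup $M = \mc M(F)$ of $G$, let
$M_c = q^{-1}(M)$ and $M_{AD} = (\mc M / Z(\mc G))(F)$ be the corresponding Levi subgroups of
$G_\Sc$ and $G_\ad$. The group $M_{AD}$ acts on $M_c$ and $M$ by conjugation, and $M$ acts on $M_c$
via $M \to M_{AD}$. We use two facts from \cite{Sil,Tad,Hen}:
\begin{itemize}
\item For $\pi \in \Irr(M)$, the pullback $q^* \pi$ is a finite direct sum of irreducible
$M_c$-representations, which are conjugate under $M$. They are supercuspidal if and only if $\pi$ is.
\item If $q$ is a closed embedding, then every irreducible $M_c$-representation occurs in this way.
\end{itemize}

Let $M^1$ be the subgroup generated by the compact subgroups of $M$. The groups $M$, $M_c$ and
$M_{AD}$ have the same reduced building $\mc B(M)$. For $y \in \mc B(M)$, the stabilizer
$M_{[y]} \subset M$ is open and compact modulo the centre. Its maximal compact subgroup is
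$M_y = M_{[y]} \cap M^1$. We define $M_{c,y} \subset M_c$ in the same way.

For $\tau \in \Irr(M_{c,y})$, we call the pair $(y,\tau)$ \emph{sharp} if
\begin{equation}\label{eq:1.1}
g \in M_{AD},\ \ \Hom_{M_{c,y} \cap M_{c,gy}}(\tau, {}^g\tau) \neq 0
\quad \Longrightarrow \quad gy = y .
\end{equation}
This notion involves only $\mc G_\Sc$ and $\mc G_\ad$.

\begin{prop}\label{prop:1.1}
Let $\pi \in \Irr(M)$, and suppose that $q^*\pi$ contains a sharp pair $(y,\tau)$.
\enuma{
\item $\pi \cong \ind_{M_{[y]}}^M \rho$ for some $\rho \in \Irr(M_{[y]})$.
\item There is a type $\tau_M \in \Irr(M_y)$ for $[M,\pi]_M$, such that $q^* \tau_M$ contains $\tau$.
}
\end{prop}
\begin{proof}
(a) Since $\pi$ has a central character, its restriction to $M_{[y]}$ is a direct sum of finite
dimensional irreducible representations. Let $\rho$ be one of those, such that $q^*\rho$
contains $\tau$. By Clifford theory, the constituents of $q^* \rho$ on $M_{c,y}$ are the
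${}^m \tau$ with $m \in M_{[y]}$.

Suppose that $g \in M$ and $\Hom_{M_y \cap M_{gy}}(\rho,{}^g\rho) \neq 0$. Pulling back along $q$,
we find $m,m' \in M_{[y]}$ such that $m^{-1} g m'$ intertwines $\tau$. By \eqref{eq:1.1} it fixes
$y$. Thus
\begin{equation}\label{eq:1.2}
\text{every } g \in M \text{ which intertwines } \rho|_{M_y} \text{ lies in } M_{[y]} .
\end{equation}
By the usual criterion \cite[11.4]{BuHe}, $\ind_{M_{[y]}}^M \rho$ is irreducible. It maps
nontrivially to $\pi$, so it is isomorphic to $\pi$.\\
(b) Let $\tau_M$ be an irreducible constituent of $\rho|_{M_y}$ whose pullback contains $\tau$.
By \eqref{eq:1.2} its intertwining in $M^1$ is $M_y$, so $\pi_1 = \ind_{M_y}^{M^1} \tau_M$ is
irreducible. Hence $\pi' \in \Irr(M)$ contains $\tau_M$ if and only if $\pi'|_{M^1}$ contains
$\pi_1$. As $\pi_1$ occurs in $\pi|_{M^1}$, that happens precisely when $\pi'$ is an unramified
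twist of $\pi$ \cite[\S VI.3]{Ren}.
\end{proof}

\section{Parahoric induction and types}\label{sec:2}

Let $P = MU$ and $\overline P = M \oU$ be opposite parabolic subgroups. We identify $U$ and $\oU$
with their counterparts in $G_\Sc$. The union of the apartments in $\mc B(G)$ of the maximal split
tori of $M$ projects onto $\mc B(M)$. We say that the points of the fibre over $y$ lie \emph{above}
$y$. The group $M_y$ fixes all of them.

For $x$ above $y$, let $U_x$ be the stabilizer of $x$ in $U$. Put $U_x^+ = U \cap G_{x,0+}$, where
$G_{x,0+}$ is the pro-$p$ radical of the parahoric subgroup at $x$. We use the same notations for
$\oU$. We call $x$ \emph{generic} if $U_x = U_x^+$ and $\oU_x = \oU{}_x^+$. This excludes a locally
finite union of hyperplanes in the fibre. For generic $x$, the Iwahori decomposition of $G_{x,0+}$
shows that
\begin{equation}\label{eq:2.1}
K := M_y G_{x,0+} = U_x M_y \oU_x
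\end{equation}
is a compact open subgroup of $G$.

For a $G$-representation $V$, let $V(U)$ be the kernel of the map to the Jacquet module $V_U$.
We consider the $M_y$-representations
\[
R_x V = e_{U_x} e_{\oU_x} V \quad \text{and} \quad X_x V = R_x V \cap V(U) .
\]
Let $\lambda$ be an irreducible representation of an open subgroup of $M_y$. We say that $\lambda$
is \emph{good} for $(G,P,x)$ if it does not occur in $X_x V$, for any $V \in \Irr(G)$. Equivalently,
for all $V \in \Irr(G)$:
\begin{equation}\label{eq:2.2}
v \in V^{\oU_x} \cap V(U) \text{ is } \lambda\text{-isotypic}
\quad \Longrightarrow \quad e_{U_x} v = 0 .
\end{equation}
This is a variant of a condition in \cite[\S 3]{Dat}. If $\lambda$ is good, then so is every
irreducible $M_y$-representation which contains $\lambda$.

\begin{lem}\label{lem:2.1}
Let $\tau_M \in \Irr(M_y)$ and let $\tau \in \Irr(M_{c,y})$ be a constituent of $q^*\tau_M$.
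\enuma{
\item If $\tau$ is good for $G_\Sc$, then $\tau_M$ is good for $G$.
\item If $q$ is a closed embedding, the converse holds as well.
\item Suppose that $\lambda$ has a $G$-cover $(J_P,\lambda_P)$, such that $J_P$ fixes $x$.
Then $\lambda$ is good.
}
\end{lem}
\begin{proof}
(a) The functor $X_x$ commutes with $q^*$ and with direct sums, and $q^* V$ is a direct sum of
irreducible representations.\\
(b) Suppose that $\tau$ occurs in $X_x V$, where $V \in \Irr(G_\Sc)$. Embed $V$ in some
$V' \in \Irr(G)$. Then $X_x V'$ contains an irreducible $M_y$-representation lying over $\tau$.
The group $M_y / M_{c,y}$ is open in the abelian group $G / G_\Sc$. By Clifford theory that
representation is therefore $\tau_M \otimes \chi$, for a character $\chi$ of $G / G_\Sc$.
So $\tau_M$ occurs in $X_x (V' \otimes \chi^{-1})$.\\
(c) Take $v$ as in \eqref{eq:2.2}. It is fixed by $J_P \cap \oU$, so by the Iwahori decomposition
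of $J_P$ the vector $e_{J_P \cap U} v$ is $\lambda_P$-isotypic. It also lies in $V(U)$. The map
$V \to V_U$ is injective on the $\lambda_P$-isotypic component \cite[Theorem 7.9]{BuKu3}. Hence
$e_{J_P \cap U} v = 0$, and $e_{U_x} v = 0$ because $J_P \cap U \subset U_x$.
\end{proof}

The representation $\tau_K$ below is the parahoric induction of $\tau_M$, see \cite{Dat,CMO}.

\begin{prop}\label{prop:2.2}
Let $\pi \in \Irr(M)$ be supercuspidal and let $\tau_M \in \Irr(M_y)$ be a type for $[M,\pi]_M$.
Suppose that $\tau_M$ is good for $(G,P,x)$, with $x$ generic. Then some $\tau_K \in \Irr(K)$ is a
type for $\mf s = [M,\pi]_G$.
\end{prop}
\begin{proof}
We first show that at most one $\tau_K \in \Irr(K)$ has the property
\begin{equation}\label{eq:2.3}
e_{U_x} e_{\oU_x} \tau_K \text{ contains } \tau_M .
\end{equation}
Let $\mc C$ be the space of functions on $K$ which are left $U_x$-invariant and right
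$\oU_x$-invariant, and whose restriction to $M_y$ is a sum of matrix coefficients of $\tau_M$.
By \eqref{eq:2.1}, $\mc C$ is an irreducible representation of $M_y \times M_y$.

Assume \eqref{eq:2.3} and give $\tau_K$ an invariant inner product. There is a $\tau_M$-isotypic
and $\oU_x$-invariant vector $v$ with $w = e_{U_x} v \neq 0$. The function
$g \mapsto \langle \tau_K(g) v, w \rangle$ lies in $\mc C$, and its value at 1 is
$\langle w,w \rangle \neq 0$. By irreducibility, all of $\mc C$ lies in the span of the matrix
coefficients of $\tau_K$. That determines $\tau_K$.

Next we claim that, for $V \in \Irr(G)$:
\begin{equation}\label{eq:2.4}
R_x V \text{ contains } \tau_M \quad \Longleftrightarrow \quad V_U \text{ contains } \tau_M .
\end{equation}
The implication from left to right holds because $\tau_M$ is good. Conversely, let
$v \in V \setminus V(U)$ be $\tau_M$-isotypic. For a suitable $a$ in the centre of $M$, the vector
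$av$ is fixed by $\oU_x$. It is still $\tau_M$-isotypic and outside $V(U)$. So $e_{U_x} a v$ is a
nonzero $\tau_M$-isotypic vector in $R_x V$.

As $\tau_M$ is a type, the right hand side of \eqref{eq:2.4} says that $V_U$ has a nonzero
component in the block $[M,\pi]_M$. By a theorem of Bernstein \cite[\S VI.10.1]{Ren}, that is the
case if and only if $V$ has cuspidal support in $\mf s$. In particular a $\tau_K$ as in
\eqref{eq:2.3} exists. By its uniqueness, the left hand side of \eqref{eq:2.4} says that $V$
contains $\tau_K$.
\end{proof}

We introduce two properties of a simply connected group $\mc G_\Sc$.
\begin{itemize}
\item[(S)] For every Levi subgroup $M_c$, every supercuspidal $\sigma \in \Irr(M_c)$ contains a
sharp pair $(y,\tau)$.
\item[(T)] Moreover, the pair can be chosen so that $\tau$ is good, for some $P$ and some generic
$x$ above $y$.
\end{itemize}
The pairs in (S), and those in (T), are permuted by $M_{AD}$. So it is enough to find one in an
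$M_{AD}$-conjugate of an unramified twist of $\sigma$.

\begin{thm}\label{thm:2.3}
Write $\mc G_\Sc = \prod_i \mathrm{Res}_{F_i/F}\, \mc G_i$.
\enuma{
\item If every $\mc G_i$ satisfies \textup{(S)} over $F_i$, then every supercuspidal
$\pi \in \Irr(G)$ is compactly induced from some $G_{[y]}$.
\item If every $\mc G_i$ satisfies \textup{(T)} over $F_i$, then every inertial equivalence class
for $G$ admits a type.
}
\end{thm}
\begin{proof}
The groups $M_c$, $M_{AD}$, $M_{c,y}$, $U$ and the buildings are the products of their analogues
for the $\mc G_i(F_i)$. Irreducible representations of these products are tensor products, and
so are the Hom-spaces in \eqref{eq:1.1}. Hence products of sharp pairs are sharp. Goodness of
$\tau$ means that $R_x V \to V_U$ is injective on $\tau$-isotypic components, and this property is
also preserved by tensor products. So $\mc G_\Sc$ satisfies (S), respectively (T).

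Let $\pi \in \Irr(M)$ be supercuspidal, and apply this to a constituent of $q^* \pi$. Part (a) is
Proposition \ref{prop:1.1}.a with $M = G$. For part (b), take $\tau_M$ from Proposition
\ref{prop:1.1}.b. It is good by Lemma \ref{lem:2.1}.a, so Proposition \ref{prop:2.2} applies.
\end{proof}

\section{Cuspidal types for standard groups}\label{sec:3}

From now on we consider one absolutely almost simple, simply connected $F$-group which satisfies
Condition \ref{cond:1}. By the classification of such groups we can write it as $\mc H_\Sc$, where
in the three cases of that condition:
\begin{itemize}
\item[(i)] $H = GL_m(D)$, for a central division algebra $D$;
\item[(ii)] $\mc H$ is the identity component of the isometry group of an $\epsilon$-hermitian
space over $F$, over a quadratic extension or over the quaternion division algebra;
\item[(iii)] $\mc H = \mc H_\Sc$, which then splits over a tamely ramified extension.
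\end{itemize}
We refer to the types $B$ and $D$ in (ii) as the \emph{orthogonal case}. There
$q : H_\Sc \to H$ has kernel $\{\pm 1\}$, and its cokernel is a finite 2-group. As $p \neq 2$, every
pro-$p$ subgroup of $H$ lifts uniquely to a pro-$p$ subgroup of $H_\Sc$, with which we identify it.
In all other cases $q$ is a closed embedding.

Let $L$ be a Levi subgroup of $H$. Let $k$ be $\C$, or in the orthogonal case
$\overline{\mathbb F}_2$. A $k$-representation of $L$ is cuspidal if its proper Jacquet modules
vanish. The literature provides a family of triples $(y,J,\lambda)$, the \emph{cuspidal types} of
$L$. Here $y \in \mc B(L)$, $J$ is open of finite index in $L_{[y]}$ and $\lambda$ is an irreducible
$k$-representation of $J$. They are as follows.
\begin{itemize}
\item For a general linear group over a division algebra, $J$ is the normalizer of a maximal
simple character $\theta$, and $\lambda$ is induced from an extended maximal simple type
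containing $\theta$. The point $y$ is the unique fixed point of $J$.
\item For a classical group, $(J,\lambda)$ is a cuspidal type in the sense of Stevens. It is built
from a skew semisimple stratum $[\Lambda,n,0,\beta]$ and a semisimple character $\theta$. The point
$y$ is given by $\Lambda$, and comes from a vertex of the building of the centralizer of $\beta$.
\item In cases (i) and (ii), $L$ is a product of such groups, and we take products of these data.
\item In case (iii), $(J,\lambda)$ is the inducing pair of a Yu datum, and $y$ is the point in that
datum.
\end{itemize}
In cases (i) and (ii), $\theta$ is a character of an open normal pro-$p$ subgroup of $J$, on which
$\lambda$ is $\theta$-isotypic. We write $\pi^\theta$ for the $\theta$-isotypic component of $\pi$.

The next theorem collects known results, in the spirit of the axioms in \cite{HeVi}.

\begin{thm}\label{thm:3.1}
\enuma{
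\item For a cuspidal type, $\ind_J^L \lambda$ is irreducible and cuspidal. Every irreducible
cuspidal $k$-representation of $L$ has this form.
\item Two cuspidal types $(y,J,\lambda)$ which induce isomorphic representations are conjugate
under $L$.
\item The family of cuspidal types is stable under conjugation by $L_{AD}$, and under twisting
$\lambda$ by characters of $L / q(L_c^1)$.
\item In case \textup{(ii)}, let $(y,J,\lambda)$ be a cuspidal type with character $\theta$, and let
$\pi$ be an irreducible cuspidal $k$-representation of $L$. For every irreducible $J$-subquotient
$\lambda'$ of $\pi^\theta$, the triple $(y,J,\lambda')$ is a cuspidal type.
}
\end{thm}
\begin{proof}[References]
(a) For general linear groups see \cite{BuKu1,SeSt1,MiSe}, for classical groups
\cite{Ste2,KuSt}, for their quaternionic forms \cite{Sko2} and for case (iii) \cite{Yu,Fin1,Fin2}.\\
(b) In the same order: \cite{BuKu1,SeSt2,MiSe}, \cite{KSS}, \cite{Sko2} and \cite{HaMu} with
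\cite[\S 3.5]{Kal}. For classical groups the result is stated for the pairs $(J,\lambda)$. Its proof
conjugates the points $y$ too: it first arranges that both types have the same $\beta$, and then
conjugates the two vertices under the centralizer of $\beta$.\\
(c) The first claim holds by transport of structure, as $L_{AD}$ acts on a classical factor by
similitudes. A character which is trivial on pro-$p$ subgroups is absorbed in the depth zero part
of $\lambda$. There remain the characters $\chi \circ \det$ of general linear and unitary groups.
Twisting by those replaces $\beta$ by $\beta + c$, for a scalar $c$ which is skew in the unitary
case. It changes neither the lattice sequence nor the groups, as in \cite[Appendix]{BuKu1}.\\
(d) We can write $\lambda' = \kappa \otimes \xi$, with $\kappa$ a $\beta$-extension and $\xi$ a
representation of the finite reductive quotient. The claim is that $\xi$ is cuspidal. Otherwise
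$\pi$ would contain the transfer of $\theta$ to a point which is not a vertex for the centralizer
of $\beta$. That forces a proper Jacquet module of $\pi$ to be nonzero, which is the main step in
the exhaustion proofs of \cite{MiSe,KuSt,Sko2}.
\end{proof}

\textbf{Remark.} For Theorem \ref{thm:A} the conjugacy of the pairs $(J,\lambda)$ is enough. For
that theorem one may redefine $y$ as the circumcentre of the bounded set of fixed points of $J$.

\begin{thm}\label{thm:3.2} \textup{\cite{BuKu4,SeSt2} and \cite{KiYu,Fin1}} \\
In cases \textup{(i)} and \textup{(iii)}, every supercuspidal $\pi \in \Irr(L)$ is induced from a
cuspidal type $(y,J,\lambda)$ with the following property. Some irreducible constituent
$\lambda^0$ of $\lambda|_{J \cap L^1}$ has an $H$-cover $(J_P,\lambda_P)$, such that $J_P$ fixes a
generic point above $y$.
\end{thm}

In \cite{KiYu} the generic point is part of the datum. The covers in \cite{BuKu4,SeSt2} fix a point
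$z$ above $y$, and satisfy $J_P \cap \oU \subset \oU{}_z^+$ for a suitable $P$. Hence they fix the
points near $z$ in the direction of $P$.

To a cuspidal type we attach the irreducible representation $\rho = \ind_J^{L_{[y]}} \lambda$, and
we call $(y,\rho)$ a \emph{cuspidal pair}. Cuspidal pairs at different points remain disjoint after
pullback to $L_c$:

\begin{lem}\label{lem:3.3}
Let $(y_1,\rho_1)$ and $(y_2,\rho_2)$ be cuspidal pairs over $k$, such that
\[
\Hom_{L_{c,y_1} \cap L_{c,y_2}} (q^*\rho_1, q^*\rho_2) \neq 0 .
\]
Then $y_1 = y_2$.
\end{lem}
\begin{proof}
The open subgroup $C = L_{[y_1]} \cap L_{[y_2]}$ of $L$ acts on this finite dimensional
Hom-space, through its image in the abelian group $L / q(L_c^1)$. So there is an eigenvector.
As $k^\times$ is divisible, the eigencharacter extends to a smooth character $\chi$ of
$L / q(L_c^1)$, and
\begin{equation}\label{eq:3.1}
\Hom_C (\rho_1 \otimes \chi, \rho_2) \neq 0 .
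\end{equation}
By Theorem \ref{thm:3.1}.c, $(y_1,\rho_1 \otimes \chi)$ is a cuspidal pair. By Mackey's formula
and Theorem \ref{thm:3.1}.a, $\rho_1 \otimes \chi$ and $\rho_2$ induce the same irreducible
$L$-representation. Theorem \ref{thm:3.1}.b yields $h \in L$ with $y_2 = h y_1$ and
$\rho_2 \cong {}^h(\rho_1 \otimes \chi)$. Now \eqref{eq:3.1} says that $h$ intertwines
$\rho_1 \otimes \chi$. The induced representation has only scalar endomorphisms, so
$h \in L_{[y_1]}$.
\end{proof}

\section{Crossing walls in classical groups}\label{sec:4}

In this section we are in case (ii). Let $\theta$ be the character underlying a cuspidal type of
$L$ with point $y$. Its values are $p$-power roots of unity, so we regard it as a complex character
also when $k = \overline{\mathbb F}_2$. Let $P = LU$ be any parabolic subgroup of $H$ with Levi
factor $L$.

\subsection{Self-dual semisimple characters}\label{par:4.1} \

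The character $\theta$ is the restriction to $L$ of a self-dual semisimple character of $H$, for
some $\beta \in \mathrm{Lie}(L)$, see \cite[\S 8]{Dat}, \cite[\S 5]{MiSt} and \cite{SkYe}.
By transfer we obtain such a character $\theta_z$ at every rational point $z$ above $y$. It comes
with groups
\[
N \subset J^1 \subset J_z ,
\]
usually denoted $H^1(\beta,\Lambda)$, $J^1(\beta,\Lambda)$ and $J(\beta,\Lambda)$. The first two lie
in $H_{z,0+}$ and are normal in $J_z$. The group $J_z$ is generated by $J^1$ and the stabilizer of
$z$ in the centralizer of $\beta$. We use the following standard properties, see
\cite{Ste1,Ste2,MiSt,KuSt} and, for quaternionic forms, \cite{Sko1,Sko2,SkYe}.
\begin{itemize}
\item[(C1)] $N$ and $J^1$ have Iwahori decompositions with respect to $(U,L,\oU)$. The character
$\theta_z$ of $N$ is trivial on $N \cap U$ and $N \cap \oU$, and equals $\theta$ on $N \cap L$.
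\item[(C2)] $J_z$ normalizes $\theta_z$. It contains every element of $H$ which fixes $z$ and
intertwines $\theta_z$.
\item[(C3)] $J_z / J^1$ is a possibly disconnected finite reductive group in characteristic $p$.
The images $\mathsf U$ and $\overline{\mathsf U}$ of $J_z \cap U$ and $J_z \cap \oU$ are the
unipotent radicals of opposite parabolic subgroups.
\item[(C4)] There is a unique $\eta \in \Irr(J^1)$ containing $\theta_z$, and it extends to a
representation $\kappa$ of $J_z$. In the symplectic space $J^1/N$, the images of $J^1 \cap U$ and
$J^1 \cap \oU$ are totally isotropic, dual to each other and orthogonal to the image of $J^1 \cap L$.
\end{itemize}
As $\eta$ is a Heisenberg representation, (C4) implies that $\eta^{J^1 \cap U}$ and
$\eta^{J^1 \cap \oU}$ are irreducible under $J^1 \cap L$, and that
\begin{equation}\label{eq:4.1}
e_{J^1 \cap U} : \eta^{J^1 \cap \oU} \to \eta^{J^1 \cap U} \quad \text{is bijective.}
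\end{equation}

\subsection{Goodness}\label{par:4.2} \

Put $\hat H = H_\Sc$ in the orthogonal case, and $\hat H = H$ otherwise. For non-quaternionic
groups $H$ the next result goes back to \cite{Dat}. We need it for $\hat H$.

\begin{prop}\label{prop:4.1}
Suppose that $|k_F| > 3$. Then $\theta$ is good for $(\hat H,P,x)$, for every rational generic
point $x$ above $y$.
\end{prop}
\begin{proof}
Let $V$ be a representation of $\hat H$, let $z$ be a rational point above $y$ and let $\hat J$ be
the preimage of $J_z$ in $\hat H$.

\emph{Step 1. For any representation $W$ of $\hat J / J^1$, the map
$e_{\mathsf U} : W^{\overline{\mathsf U}} \to W^{\mathsf U}$ is injective.}

For $J_z/J^1$ this holds over any field of characteristic different from $p$, by (C3) and the
theorem of Howlett and Lehrer \cite{HoLe}. It then holds for every subgroup containing $\mathsf U$
and $\overline{\mathsf U}$, since a representation of a subgroup embeds in its induction. In the
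orthogonal case, $\hat J / J^1$ is a central extension of such a subgroup by $\{\pm 1\}$. We may
assume that $W$ is irreducible and has coefficients in $\overline{\mathbb Q}_2$. On the reduction
of a stable lattice $-1$ acts trivially. Therefore our map is injective after reduction, and
so it is injective.

\emph{Step 2. $J_z \cap U$ acts trivially on $\kappa^{J^1 \cap U}$, and likewise for $\oU$.}

The commutators of $J_z \cap U$ with $J^1 \cap L$ lie in $J^1 \cap U$. By Schur's lemma
$J_z \cap U$ acts through a character $\psi$. Let $\mc A$ be the maximal split central torus of
$\mc L$, and let $A_0 \cong \mc A(k_F)$ be the group of elements of $\mc A(F)$ of finite order prime
to $p$. It fixes $\beta$ and $z$, so it lies in $J_z$ and fixes $\psi$. In the usual coordinates the
roots of $\mc A$ in $U$ have the form $\pm e_i \pm e_j$, $\pm e_i$ or $\pm 2 e_i$. As $|k_F| > 3$,
none of them is trivial on $A_0$. Thus $A_0$ acts on the pro-$p$ group $J_z \cap U$ without
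nontrivial fixed points. By coprime action $J_z \cap U = [J_z \cap U, A_0]$, so $\psi = 1$.

\emph{Step 3. If $v \in V^{\oU_z}$ is $\theta$-isotypic and $e_{U_z} v = 0$, then $e_{U_z^+} v = 0$.}

Let $e_{\theta_z}$ be the projection onto $V^{\theta_z}$. By (C1)
\[
v_1 := e_{\theta_z} v = e_{N \cap U} v , \quad \text{so} \quad e_{U_z} v_1 = 0 .
\]
By (C2), $v_1$ is fixed by $J_z \cap \oU$. Also by (C2), $e_{\theta_z} u e_{\theta_z} = 0$ for
$u \in U_z \setminus J_z$. Hence $e_{\theta_z} e_{U_z} e_{\theta_z}$ is a nonzero multiple of
$e_{J_z \cap U} e_{\theta_z}$, and $e_{J_z \cap U} v_1 = 0$.

By (C4) we have $V^{\theta_z} = \kappa \otimes W$, for a representation $W$ of $\hat J / J^1$.
Step 2 shows that the $(J_z \cap \oU)$-invariants in this space are
$\eta^{J^1 \cap \oU} \otimes W^{\overline{\mathsf U}}$, and that $e_{J_z \cap U}$ acts as
$e_{J^1 \cap U} \otimes e_{\mathsf U}$. By \eqref{eq:4.1} and Step 1 this operator is injective on
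those invariants. So $v_1 = 0$, and $e_{U_z^+} v = 0$ because $N \cap U \subset U_z^+$.

\emph{Step 4. Proof of \eqref{eq:2.2}.}

Choose a cocharacter $\nu$ of $\mc A$ such that the groups $U_{x + t\nu}$ increase with $t$ and
exhaust $U$. The groups $\oU_{x + t\nu}$ then decrease. For $z$ on this line and small
$\epsilon > 0$:
\[
U_{z + \epsilon \nu} = U_z \quad \text{and} \quad U_{z - \epsilon\nu} = U_z^+ .
\]
Let $v \in V^{\oU_x} \cap V(U)$ be $\theta$-isotypic. There is a smallest $t \geq 0$ such that
$e_{U_z} v = 0$ for $z = x + t\nu$. Suppose that $t > 0$. Then $U_z \neq U_z^+$, so $z$ is rational.
Moreover $v$ is fixed by $\oU_z \subset \oU_x$. Step 3 gives $e_{U_{z - \epsilon\nu}} v = 0$, which
contradicts the choice of $t$. Hence $e_{U_x} v = 0$.
\end{proof}

\section{Simply connected groups}\label{sec:5}

We keep the notations of Section \ref{sec:3}. Let $\sigma \in \Irr(L_c)$ be supercuspidal.

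\subsection{Derived groups of standard groups} \

\begin{prop}\label{prop:5.1}
Suppose that we are not in the orthogonal case. Then $\mc H_\Sc$ satisfies \textup{(S)}. It
satisfies \textup{(T)} as well, provided that $|k_F| > 3$ in case \textup{(ii)}.
\end{prop}
\begin{proof}
Choose $\pi \in \Irr(L)$ containing $\sigma$. It is induced from a cuspidal type $(y,J,\lambda)$,
which in cases (i) and (iii) we take as in Theorem \ref{thm:3.2}. Let $(y,\rho)$ be the associated
cuspidal pair. Let $\tau_L$ be an irreducible constituent of $\rho|_{L_y}$ which contains
$\lambda^0$ in cases (i) and (iii), and contains $\theta$ in case (ii). Let $\tau$ be an irreducible
constituent of $\tau_L|_{L_{c,y}}$. It occurs in an $L$-conjugate of $\sigma$.

If $g \in L_{AD}$ intertwines $\tau$, then Lemma \ref{lem:3.3} applies to the cuspidal pairs
$(y,\rho)$ and $(gy,{}^g\rho)$. Hence $gy = y$, and $(y,\tau)$ is sharp.

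The representation $\tau_L$ is good for $H$, for some $P$ and some generic point above $y$.
In cases (i) and (iii) this follows from Lemma \ref{lem:2.1}.c, and in case (ii) from Proposition
\ref{prop:4.1}. By Lemma \ref{lem:2.1}.b, $\tau$ is good for $H_\Sc$.
\end{proof}

\subsection{Spin groups} \

\begin{prop}\label{prop:5.2}
In the orthogonal case $\mc H_\Sc$ satisfies \textup{(S)}. If $|k_F| > 3$, it satisfies \textup{(T)}.
\end{prop}
\begin{proof}
Identify $\C$ with $\overline{\mathbb Q}_2$. After an unramified twist, the central character of
$\sigma$ has finite order. Consider the general spin group
$\tilde{\mc H} = (\mc H_\Sc \times GL_1)/\mu_2$. By Hilbert 90, its Levi subgroup $\tilde L$ over
$L$ fits in an exact sequence
\[
1 \to F^\times \to \tilde L \to L \to 1 .
\]
The subgroup $L_c F^\times$ has finite index in $\tilde L$, and $L_c \cap F^\times = \{\pm 1\}$.
Choose a character $\omega$ of $F^\times$ of 2-power order with $\omega(-1) = \sigma(-1)$, and put
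\[
\Pi = \ind_{L_c F^\times}^{\tilde L} (\sigma \otimes \omega) .
\]
The restriction of $\Pi$ to $L_c$ is a finite direct sum of $L_{AD}$-conjugates of $\sigma$.

As $\Pi$ is cuspidal of finite length, and its central characters have finite order, it has a
stable admissible lattice $\Omega$ whose reduction $\overline\Pi$ has finite length
\cite[II.4.12 and II.5.11]{Vig}. The reduction of $\omega$ is trivial, so $\overline\Pi$ is an
$\overline{\mathbb F}_2$-representation of $L$.

Let $U'$ be the unipotent radical of a proper parabolic subgroup of $L$. Every vector of $\Omega$
is killed by $e_C$, for some compact open subgroup $C \subset U'$. Since $C$ is pro-$p$, the same
holds in $\overline\Pi$. Hence all irreducible subquotients of $\overline\Pi$ are cuspidal.

Pick one of them. By Theorem \ref{thm:3.1}.a it contains a cuspidal type $(y,J,\lambda)$, with a
character $\theta$ of a pro-$p$ group. Lift that group to $L_{c,y}$, and lift $\theta$ to
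characteristic zero. Both lifts are unique, so they are normalized by the preimage
$\tilde J \subset \tilde L$ of $J$. The projection onto $\theta$-isotypic vectors is integral and
exact. Therefore $\Pi^\theta$ is a nonzero finite dimensional $\tilde J$-representation, with a
lattice $\Omega^\theta$ that reduces to $\overline\Pi{}^\theta$. By Theorem \ref{thm:3.1}.d, all
composition factors of $\overline\Pi{}^\theta$ are cuspidal types with point $y$. Thus
\[
\tilde\rho = \ind_{\tilde J}^{\tilde L_{[y]}} \, \Pi^\theta
\]
has a stable lattice whose reduction has composition factors $\rho_1,\ldots,\rho_r$, where every
$(y,\rho_i)$ is a cuspidal pair of $L$ over $\overline{\mathbb F}_2$.

Let $\tau$ be an irreducible $L_{c,y}$-subrepresentation of $\Pi$ which contains $\theta$. It occurs
in an $L_{AD}$-conjugate of $\sigma$. It lies in the image of the natural map $\tilde\rho \to \Pi$,
so it is a direct summand of $\tilde\rho|_{L_{c,y}}$.

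Suppose that $g \in L_{AD}$ intertwines $\tau$, and put $C = L_{c,y} \cap L_{c,gy}$. There is a
nonzero $C$-homomorphism $\tilde\rho \to {}^g\tilde\rho$. After rescaling, it preserves the lattices
and has nonzero reduction. By the left exactness of $\Hom_C$ in both variables, there are $i,j$ with
\[
\Hom_C (q^*\rho_i, q^* ({}^g\rho_j)) \neq 0 .
\]
Lemma \ref{lem:3.3}, with $k = \overline{\mathbb F}_2$, shows that $gy = y$. So $(y,\tau)$ is sharp.

Finally, suppose that $|k_F| > 3$. Then $\theta$ is good for $H_\Sc$ by Proposition \ref{prop:4.1}.
As $\tau$ contains $\theta$, it is good too.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Apply Propositions \ref{prop:5.1} and \ref{prop:5.2} to the groups $\mc G_i$ over $F_i$. Under
Condition \ref{cond:1} they all satisfy (S), and under the hypothesis of Theorem \ref{thm:B} they all
satisfy (T). Both results now follow from Theorem \ref{thm:2.3}.
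\end{proof}

\end{document}
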